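\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\def\P{\mathbb{P}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Num}{Num}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}

\title[The cone conjecture and Mori dream rational surfaces]{The cone conjecture for arbitrarily singular Calabi--Yau surfaces and Mori dream rational surfaces}
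\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Morrison--Kawamata cone conjecture for every normal projective complex surface with numerically trivial canonical divisor, with no assumption on the singularities. We also prove it for every smooth rational surface with pseudo-effective anticanonical divisor whose nef divisors are semiample. It follows that a smooth rational surface with pseudo-effective anticanonical divisor is a Mori dream space if and only if its periods are torsion and its automorphisms act on the Picard group through a finite group.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

All varieties in this paper are defined over $\C$. Let $S$ be a smooth projective rational surface with pseudo-effective anticanonical divisor, and let $-K_S=P+N$ be the Zariski decomposition. When is $S$ a Mori dream space, that is, when is its Cox ring finitely generated? For $\kappa(-K_S)=2$ it always is (\cite{TVV10}, \cite{CS08}), and $S$ is built from a singular del Pezzo surface by resolving and then making redundant blow-ups (\cite{Sak84}, \cite{HP1}). For $\kappa(-K_S)=1$, Artebani and Laface (\cite{AL11}) gave the answer in terms of a Mordell--Weil group. For $\kappa(-K_S)=0$, Laface and Testa (\cite{LT11}) determined when all nef divisors are semiample, while Hwang and Park (\cite{HP2}) constructed many examples and raised the classification problem. What was missing is control of the shape of the nef cone. We supply it here, and obtain one criterion for all three cases.

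Write $\Aut^*(S)$ for the image of $\Aut(S)$ in the isometry group of the N\'eron--Severi lattice. We say that $S$ has \emph{torsion periods} if one of the following holds:
\begin{itemize}
\item $\kappa(-K_S)\geq 1$;
\item $|-K_S|=\emptyset$;
\item $\kappa(-K_S)=0$, $|-K_S|=\{D\}$, and every line bundle on $S$ of degree zero on each component of $D$ has torsion image in $\Pic(D)$.
\end{itemize}

\begin{theorem}\label{mds}
A smooth projective rational surface $S$ with pseudo-effective anticanonical divisor is a Mori dream space if and only if $S$ has torsion periods and $\Aut^*(S)$ is finite.
\end{theorem}

This is the analogue of the criteria for K3 surfaces (\cite{AHL10}) and for klt Calabi--Yau pairs (\cite[Corollary 5.1]{Tot10}). It is a consequence of the following description of the nef effective cone $\Nef^e(S)$.

\begin{theorem}\label{cone}
Let $S$ be a smooth projective rational surface with pseudo-effective anticanonical divisor. Suppose that $S$ has torsion periods, or equivalently, that every nef divisor on $S$ is semiample. Then $\Aut(S)$ acts on $\Nef^e(S)$ with a rational polyhedral fundamental domain, and the negative curves on $S$ form finitely many orbits.
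\end{theorem}

In particular, the conclusion holds for every Coble surface, i.e., every smooth projective rational surface with $|-K_S|=\emptyset$ and $|-2K_S|\neq\emptyset$. This settles the finiteness problem studied by Dolgachev and Zhang (\cite{DZ01}).

The main case of Theorem \ref{cone} is $P=0$. Here $N$ contracts to a surface with numerically trivial canonical divisor, whose singularities may be worse than log canonical. The Morrison--Kawamata cone conjecture is formulated only for klt singularities. It turns out that, for surfaces without boundary, this restriction is unnecessary.

\begin{theorem}\label{cy}
Let $Y$ be any normal projective surface with $K_Y\equiv 0$. Then $\Aut(Y)$ acts on $\Nef^e(Y)$ with a rational polyhedral fundamental domain.
\end{theorem}

We also obtain the counterpart of Sakai's structure theorem in anticanonical Iitaka dimension zero.

\begin{corollary}\label{sakai}
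The smooth Mori dream rational surfaces with $\kappa(-K)=0$ are exactly the surfaces constructed as follows. Take a $\Q$-factorial normal projective rational surface $Y$ without Du Val points such that $K_Y\equiv 0$ and $\Aut^*(Y)$ is finite. Pass to its minimal resolution, and perform a finite sequence of redundant blow-ups at points $p$ with $\mult_pN>1$.
\end{corollary}

The cone conjecture is due to Sterk (\cite{Ste85}) for K3 surfaces and to Totaro (\cite{Tot10}) for klt Calabi--Yau pairs of dimension two. We use Totaro's theorem for the klt cases of our results. Beyond these, the closest work is that of Li (\cite{Li25}), who proved Theorem \ref{cone} for surfaces with an anticanonical cycle of rational curves and trivial periods, using the global Torelli theorem of \cite{GHK15}. Lazi\'c, Stenger, and Xie (\cite{LSX26}) treat klt generalised pairs. Our theorems place no condition on the singularities of $N$ or on the size of its coefficients.

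Theorems \ref{cone} and \ref{cy} conflict with one published example. In \cite[Section 1]{Tot10}, a log canonical surface with $K\equiv0$ is presented as a counterexample to the cone conjecture, on the authority of \cite[Example 6.10]{DZ01}. By our results it cannot be one. Example \ref{dz} shows by hand where the automorphisms of such surfaces come from.

No global Torelli theorem is used in the non-klt case. We show that a rational surface is infinitesimally rigid once an anticanonical divisor, as a scheme, and the restrictions of all line bundles to it are fixed. Since polarizations of a given degree form a bounded family, this forces automorphisms to exist. The method needs an effective pluri-anticanonical divisor, and it gives no information when $\kappa(-K_S)=-\infty$.

Section \ref{setupsec} fixes notation and relates periods to semiampleness. In Section \ref{polsec}, we reduce the cone conjecture to a finiteness statement for polarizations. Section \ref{rigsec} contains the rigidity argument. We prove Theorem \ref{cy} in Section \ref{cysec}, and the other results in Section \ref{ratsec}. Section \ref{exsec} gives examples.

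\section{Basic setup}\label{setupsec}

In this section, we collect notation and the facts on semiample divisors that we need.

\subsection{Cones}
Let $Y$ be a normal projective surface. We denote by $\Num(Y)$ the lattice of Cartier divisors modulo numerical equivalence, and put $N^1(Y)=\Num(Y)\otimes\R$. Let $\Nef^+(Y)$ be the cone generated by nef Cartier divisors, and let $\Nef^e(Y)$ be the cone of nef classes which are nonnegative combinations of effective Cartier divisors. We always have $\Nef^e(Y)\subseteq\Nef^+(Y)$, because nefness of a nonnegative combination of finitely many given effective divisors is tested on their components.

Weil divisors are intersected in the sense of Mumford. Thus $K_Y\equiv0$ means that the minimal resolution $S$ satisfies $-K_S\equiv N$ for an exceptional $\Q$-divisor $N$. This divisor is effective, and its support is the full preimage of the singular points which are not Du Val.

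If $S$ is smooth and $-K_S=P+N$ is pseudo-effective, then $C^2\geq-2$ for every curve $C\not\subseteq\Supp N$ by adjunction. So the self-intersection numbers of irreducible curves on $S$ are bounded below.

We use the following two results.

\begin{theorem}[{\cite[Theorem 4.1]{Tot10}}]\label{totaro}
Let $(Y,\Delta)$ be a projective klt pair of dimension two with $\Delta\geq0$ and $K_Y+\Delta\equiv0$. Then $\Aut(Y)$ acts on $\Nef^e(Y)$ with a rational polyhedral fundamental domain.
\end{theorem}

\begin{theorem}[{\cite[4.1 and 4.14]{Loo14}}]\label{looijenga}
Let $\Gamma\subseteq\Aut(Y)$ be a subgroup. If the $\Gamma$-translates of a rational polyhedral cone in $\Nef^+(Y)$ cover the ample cone, then $\Gamma$ acts on $\Nef^+(Y)$ with a rational polyhedral fundamental domain.
\end{theorem}

\subsection{Periods and semiampleness}
Let $S$ be a smooth projective rational surface with pseudo-effective $-K_S=P+N$. Then $\kappa(-K_S)\geq0$ (\cite[Lemma 3.1]{Sak84}). Every nef divisor on $S$ is effective by Riemann--Roch, so $\Nef^e(S)=\Nef^+(S)$. A nef divisor $L$ is semiample if $-K_S.L>0$ (\cite[Lemma 3.1]{LT11}), and also if $\kappa(L)=1$.

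The next lemma is essentially contained in \cite[Sections 4 and 5]{LT11}. We include a proof of the form we use.

\begin{lemma}\label{semi}
The surface $S$ has torsion periods if and only if every nef divisor on $S$ is semiample. If this holds and $\kappa(-K_S)=0$, then $P=0$, and $\Supp N$ is the exceptional locus of a birational morphism $S\to Y$ onto a $\Q$-factorial normal projective surface with $K_Y\equiv0$.
\end{lemma}

\begin{proof}
Assume that $S$ has torsion periods. Let $L\neq0$ be a nef divisor. We may assume $K_S.L=0$, so that $P.L=0$. By the Hodge index theorem, this is impossible for $\kappa(-K_S)=2$, and for $\kappa(-K_S)=1$ it makes $L$ proportional to the semiample divisor $P$. So let $\kappa(-K_S)=0$, and let $D\sim_\Q-K_S$ be the unique effective $\Q$-divisor. Then $L$ has degree zero on every component of $D$. When $L$ is big, let $E$ be the union of the curves on which $L$ has degree zero. It is negative definite.

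Suppose that $|-K_S|=\emptyset$, i.e., that $D$ is not integral. We claim that $|K_S+W|=\emptyset$ for every effective divisor $W$ with $\kappa(W)=0$. Indeed, a member $M$ would satisfy $M+D\sim_\Q W$, hence $D=W-M$. If $L^2=0$, then $L$ and $K_S+L$ are effective by Riemann--Roch, and the claim gives $\kappa(L)=1$. If $L$ is big, the claim gives $h^1(\OO_W)=h^0(K_S+W)=0$ for every $W>0$ supported on $E$. By \cite{Art62}, $E$ contracts to rational singularities on a projective surface, and $L$ descends to an ample divisor.

Suppose that $D$ is integral. After taking a multiple, $L|_D$ is trivial, and we have an exact sequence
$$0\to\OO_S(K_S+L)\to\OO_S(L)\to\OO_D\to0.$$
If $L^2=0$, then $h^1(L)\geq h^1(\OO_D)=1$ and $\chi(L)=1$, so $h^0(L)\geq2$. If $L$ is big, then $H^1(K_S+L)=0$, so $L$ has a section vanishing nowhere on $D$. This section vanishes nowhere on the union $E'$ of the connected components of $E$ which meet $D$. The other connected components consist of $(-2)$-curves. After contracting them, $L$ is the sum of an ample $\Q$-divisor and an effective $\Q$-divisor supported on $E'$. Thus its stable base locus is empty.

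Conversely, assume that all nef divisors are semiample and that $\kappa(-K_S)=0$. Then $P=0$. Let $V\subseteq N^1(S)$ be the orthogonal complement of the components of $N$. The orthogonal projection to $V$ of an ample divisor is nef and big, and it has degree zero exactly on the components of $N$. These projections span $V$, and being semiample they all define the same contraction $S\to Y$. So every divisor with class in $V$ has a multiple which is pulled back from a Cartier divisor on $Y$. Hence $Y$ is $\Q$-factorial and $S$ has torsion periods.
\end{proof}

\section{Polarizations and fundamental domains}\label{polsec}

In this section, we reduce the cone conjecture to the following property.

\begin{definition}
A subgroup $\Gamma\subseteq\Aut(Y)$ has \emph{property} (F) if, for every $d>0$, the ample classes $H\in\Num(Y)$ with $H^2=d$ form finitely many $\Gamma$-orbits.
\end{definition}

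Property (F) passes to subgroups of finite index. It is a well-known consequence of the cone conjecture (see \cite{Ste85}, and \cite{Ser26} for related finiteness questions). We need the converse. The finiteness of walls in the proof below is also the tool of \cite{MY15}.

\begin{proposition}\label{red}
Let $Y$ be a normal projective surface with a resolution on which the self-intersection numbers of irreducible curves are at least $-c$, where $c>0$. If $\Gamma\subseteq\Aut(Y)$ has property \textup{(F)}, then $\Gamma$ acts on $\Nef^+(Y)$ with a rational polyhedral fundamental domain.
\end{proposition}

\begin{proof}
Put $\Lambda=\Num(Y)$. Let $\mathcal C\subseteq N^1(Y)$ be the positive cone, and let $O^+(\Lambda)$ be the group of isometries of $\Lambda$ preserving it. Set
$$R=\{w\in\Lambda^\vee : -c\leq w^2<0\}.$$
Intersection with a curve $C\subseteq Y$ is given by a vector $w_C\in\Lambda^\vee$, namely the orthogonal projection of the strict transform of $C$ to $N^1(Y)$. The complement of $N^1(Y)$ on the resolution is negative definite, so $w_C^2\geq-c$. If $w_C^2\geq0$, then $w_C$ is nonnegative on $\overline{\mathcal C}$. Hence $\Nef(Y)$ is cut out of $\overline{\mathcal C}$ by inequalities $w.x\geq0$ with $w\in R$.

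By reduction theory (\cite[Chapter II]{AMRT}), there is a rational polyhedral cone $\Pi\subseteq\overline{\mathcal C}$ whose $O^+(\Lambda)$-translates cover $\mathcal C$. We claim that only finitely many $w\in R$ change sign on $\Pi$. Among a fixed finite set of integral generators of $\Pi$, there are then $x,y$ such that $\alpha=w.x$ and $\beta=-w.y$ are positive integers. Write $w=w'+w''$, where $w'$ lies in the plane spanned by $x,y$ and $w''$ lies in its negative definite complement. Then
$$-c\leq w^2\leq (w')^2=-\frac{y^2\alpha^2+2(x.y)\alpha\beta+x^2\beta^2}{(x.y)^2-x^2y^2}<0 .$$
As $x.y>0$, this bounds $\alpha$ and $\beta$, and hence $w'$. It also gives $(w'')^2\geq-c$. The claim follows.

Thus $\Pi$ is a union of finitely many full-dimensional rational polyhedral cones $\Pi_j$ on which no element of $R$ changes sign. Call a translate $g\Pi_j$, with $g\in O^+(\Lambda)$, \emph{good} if it contains an ample class. Since $R$ is $O^+(\Lambda)$-invariant, the good translates lie in $\Nef^+(Y)$, and they cover the ample cone.

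Choose an integral interior point $h_j\in\Pi_j$. If $g\Pi_j$ is good, then $gh_j$ is ample of square $h_j^2$. The stabilizer of $h_j$ in $O^+(\Lambda)$ is finite, so (F) implies that the good translates form finitely many $\Gamma$-orbits. Now apply Theorem \ref{looijenga} to the cone generated by a set of representatives.
\end{proof}

\section{Rigidity along an anticanonical divisor}\label{rigsec}

In this section, we construct automorphisms. We start from an infinitesimal Torelli theorem. For a cycle of rational curves, such a statement goes back to \cite{Loo81} (see also \cite{GHK15}). Fixing the scheme structure lets us take any anticanonical divisor.

\begin{lemma}\label{torelli}
Let $D$ be a projective scheme of dimension one. Let $f\colon\mathcal X\to T$ be a smooth projective family of rational surfaces over a smooth connected variety, and let $j\colon D\times T\to\mathcal X$ be a closed embedding over $T$ such that each $j_t(D)$ is an anticanonical divisor of $X_t$. Let $L_1,\dots,L_\rho$ be line bundles on $\mathcal X$ which restrict to a basis of every $\Pic(X_t)$. Assume that each $j_t^*L_i\in\Pic(D)$ is independent of $t$. Then, for all $t,t'\in T$, there is an isomorphism $\psi\colon X_t\to X_{t'}$ with
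$$\psi\circ j_t=j_{t'}\qquad\text{and}\qquad\psi^*(L_i|_{X_{t'}})\simeq L_i|_{X_t}\quad\text{for all } i.$$
\end{lemma}

\begin{proof}
The image $\mathcal D$ of $j$ is a relative Cartier divisor. Let $\partial$ be a vector field on an affine open subset of $T$, and use the same letter for the induced derivation on the product with $D$. Since $f$ is smooth, $\partial$ has local lifts $\partial_\alpha$ to $\mathcal X$ satisfying
\begin{equation}\label{lift}
j^*\circ\partial_\alpha=\partial\circ j^*.
\end{equation}
The differences $\partial_\beta-\partial_\alpha$ define a section $\theta$ of $R^1f_*T_{\mathcal X/T}(-\mathcal D)$. On each fiber we have
$$T_{X_t}(-D)\simeq T_{X_t}\otimes\omega_{X_t}\simeq\Omega^1_{X_t},$$
and $h^1(\Omega^1_{X_t})=\rho$. So this direct image is locally free and commutes with base change.

Let $g_{\alpha\beta}$ be transition functions of $L_i$, and consider the $1$-cochain
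$$c_{\alpha\beta}=(\partial_\alpha\log g_{\alpha\beta})|_{X_t}$$
of $\OO_{X_t}$. By \eqref{lift}, its restriction to $D$ is a cocycle whose class in $H^1(\OO_D)$ is the derivative of the map $t\mapsto j_t^*L_i$. This class vanishes by assumption. Its image under the connecting map $H^1(\OO_D)\to H^2(\OO_{X_t}(-D))$ is represented by
$$c_{\beta\gamma}-c_{\alpha\gamma}+c_{\alpha\beta}=(\partial_\beta-\partial_\alpha)\log g_{\beta\gamma}.$$
This is the Serre duality pairing of $\theta_t\in H^1(T_{X_t}\otimes\omega_{X_t})$ with $c_1(L_i)\in H^1(\Omega^1_{X_t})$. Since $X_t$ is rational, the classes $c_1(L_i)$ span $H^1(\Omega^1_{X_t})$. Therefore $\theta_t=0$ for all $t$, and $\theta=0$.

So $\partial$ has a global lift satisfying \eqref{lift}. As $f$ is proper, the flows of such lifts identify $X_t$ with all nearby fibers, compatibly with $j$ and with the classes $c_1(L_i)$. These isomorphisms are algebraic by GAGA. The lemma follows because $T$ is connected.
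\end{proof}

\begin{proposition}\label{key}
Let $X$ be a smooth projective rational surface, let $D\in|-K_X|$, and let $\mu\colon X\to Z$ be a birational morphism onto a normal projective surface which contracts $D$. Let $V\subseteq\mu^*N^1(Z)$ be a rational subspace containing the pull-back of an ample class, and put
$$\Gamma_V=\{\gamma\in\Aut(X) : \gamma|_D=\mathrm{id}_D\ \text{ and }\ \gamma^*|_{V^\perp}=\mathrm{id}\}.$$
Then, for every $d>0$, the classes $H\in V\cap\Pic(X)$ with $H^2=d$ which are pull-backs of ample classes of $Z$ form finitely many $\Gamma_V$-orbits.
\end{proposition}

\begin{proof}
Suppose that $\mathcal H$ is an infinite set of such classes, no two of them in the same orbit. Note that $V^\perp$ is negative definite and contains $K_X$ and all $\mu$-exceptional curves.

\smallskip
\noindent\emph{Step 1: uniform embeddings.}
Fix $c>0$ such that $C^2\geq-c$ for all irreducible curves $C\subseteq X$. Fix a $\mu$-exceptional divisor $E$ with $E.C<0$ for every $\mu$-exceptional curve $C$. Let $H\in\mathcal H$, and let $C$ be a curve which is not exceptional, so that $H.C\geq1$. The Cauchy--Schwarz inequality in $H^\perp$ gives
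$$(E.C)^2\leq|E^2|\Big(\frac{(H.C)^2}{d}-C^2\Big)\leq|E^2|(1+c)(H.C)^2.$$
Choose a positive integer $m$ with $m^2>|E^2|(1+c)$. Then $mH-E$ is ample for every $H\in\mathcal H$ by the Nakai--Moishezon criterion. By Reider's theorem (\cite{Rei88}),
$$A_H=K_X+4(mH-E)$$
is very ample. The numbers $A_H^2$, $A_H.K_X$, and $h^0(A_H)$ do not depend on $H$. Neither does $A_H.u$ for any fixed $u\in V^\perp$.

\smallskip
\noindent\emph{Step 2: a family.}
By Step 1, a Hilbert scheme and a scheme of morphisms provide a scheme $T_0$ of finite type, parametrizing smooth surfaces $X_t\subseteq\P^r$ with closed embeddings $j_t\colon D\to X_t$, with the following property. For each $H\in\mathcal H$, there are a point $t_H\in T_0$ and an isomorphism $\varphi_H\colon X\to X_{t_H}$ such that
$$\varphi_H|_D=j_{t_H}\qquad\text{and}\qquad\varphi_H^*\OO(1)=A_H.$$
Let $T\subseteq T_0$ be minimal among the closed subsets containing $t_H$ for infinitely many $H$, and discard the other members of $\mathcal H$. Then $T$ is irreducible (possibly a point), and every infinite subset of $\mathcal H$ has dense image in $T$.

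This density persists if we replace $T$ by a dense open subset, discarding finitely many $H$, or by an irreducible finite cover, lifting the points $t_H$. After such replacements, $T$ is smooth, every $X_t$ is rational, and every $j_t(D)$ is an anticanonical divisor. By spreading out a basis of the Picard group of the geometric generic fiber, we may also assume that there are line bundles $L_1,\dots,L_\rho$ restricting to a basis of every $\Pic(X_t)$.

Let $\Lambda=\bigoplus\Z L_i$, with the intersection form of the fibers, and let $a\in\Lambda$ be the class of $\OO(1)$. Pulling back by $\varphi_H$ defines an isometry $g_H\colon\Lambda\to\Pic(X)$ with $g_H(a)=A_H$.

\smallskip
\noindent\emph{Step 3: the restrictions to $D$ are constant.}
For $u\in V^\perp\cap\Pic(X)$, the square of $g_H^{-1}(u)$ and its product with $a$ are independent of $H$. By the Hodge index theorem, this leaves finitely many possibilities for $g_H^{-1}(u)$. Passing to an infinite subset of $\mathcal H$, we may assume that all the maps $g_H^{-1}$ agree on $V^\perp\cap\Pic(X)$. Let $\Lambda_1\subseteq\Lambda$ be their common image, and put $\Lambda_0=\Lambda_1^\perp$. Then $g_H(\Lambda_0)=V\cap\Pic(X)$, and $e\Lambda\subseteq\Lambda_0\oplus\Lambda_1$ for some integer $e>0$.

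A line bundle pulled back from $Z$ is trivial on $D$, since $\mu(D)$ is finite. So $V\cap\Pic(X)$ has finite image in $\Pic(D)$. It follows that $g_H(eL_i)|_D$ takes finitely many values as $H$ varies. The $e$-torsion subgroup of $\Pic(D)$ is finite, so the same is true of
$$g_H(L_i)|_D=j_{t_H}^*L_i.$$
Pass to an infinite subset of $\mathcal H$ on which these values are constant. The morphisms $T\to\Pic_D$ given by $t\mapsto j_t^*L_i$ are then constant on a dense subset, and hence constant.

\smallskip
\noindent\emph{Step 4: conclusion.}
Take $H\neq H'$ in $\mathcal H$. Let $\psi\colon X_{t_H}\to X_{t_{H'}}$ be given by Lemma \ref{torelli}, and put $\gamma=\varphi_{H'}^{-1}\circ\psi\circ\varphi_H$. Then $\gamma|_D=\mathrm{id}_D$ and $\gamma^*=g_H\circ g_{H'}^{-1}$. Thus $\gamma\in\Gamma_V$ and $\gamma^*A_{H'}=A_H$. As $K_X,E\in V^\perp$, we get $\gamma^*H'=H$, a contradiction.
\end{proof}

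\section{Surfaces with numerically trivial canonical divisor}\label{cysec}

In this section, $Y$ is a normal projective surface with $K_Y\equiv0$ which is not klt. Its minimal resolution is birationally ruled, since $N\neq0$. We establish property (F) for $Y$ and deduce Theorem \ref{cy}.

\subsection{Irrational surfaces}

\begin{lemma}\label{irr}
Let $X$ be a smooth projective surface birationally ruled over a curve of genus $q\geq1$. For every $d>0$, only finitely many nef classes $H\in\Num(X)$ satisfy $K_X.H=0$ and $H^2=d$.
\end{lemma}

\begin{proof}
Choose a birational morphism to a $\P^1$-bundle $X_0$. Let $F$ be a fiber, and let $E_i$ be the total transforms of the exceptional curves. Write
$$H=-\tfrac a2K_{X_0}+bF-\sum m_iE_i,$$
where $a=H.F$ and $m_i=H.E_i$ are integers. Since $E_i$ and $F-E_i$ are effective classes, $0\leq m_i\leq a$. The equation $K_X.H=0$ reads $2b=\sum m_i-\frac a2K_{X_0}^2$. Using $K_{X_0}^2=8(1-q)$, we obtain
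$$d=2(q-1)a^2+\sum m_i(a-m_i).$$
All terms are nonnegative and one is positive, so $a\leq d+1$. This bounds the $m_i$, and $b$ is determined by $a$ and the $m_i$.
\end{proof}

\subsection{Rational surfaces}

\begin{proposition}\label{rat}
Assume that $Y$ is rational. Let $S$ be obtained from the minimal resolution of $Y$ by finitely many successive blow-ups at points $p$ with $\mult_pN>1$. Then there is a subgroup $\Gamma\subseteq\Aut(Y)$ with property \textup{(F)} whose action lifts to $S$.
\end{proposition}

\begin{proof}
Since $S$ is rational, $K_S+N\sim_\Q0$, and so $K_Y$ is torsion. Let $\nu\colon Z\to Y$ be the index one cover. It is \'etale in codimension one, with cyclic Galois group $G=\langle\sigma\rangle$, and $\omega_Z$ is generated by a $2$-form $\Omega$ which is an eigenvector of $\sigma$. As $Y$ is not klt, $Z$ is not klt (\cite[Proposition 5.20]{KM98}). On the minimal resolution of $Z$, the form $\Omega$ therefore has poles, and it has no zeros.

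Let $C\subseteq S$ be a component of $N$ with coefficient $n_C>1$. If $C'$ is a divisor over $Z$ lying above $C$, with ramification index $e$, then
$$1+\ord_{C'}\Omega=e(1-n_C)<0.$$
So $\Omega$ has a pole along each of these finitely many divisors $C'$. Starting from the minimal resolution of $Z$, blow up the $G$-orbits of their centers until all of them appear. Each center lies on the polar divisor of $\Omega$, so no zeros are created. We obtain a $G$-equivariant resolution $\mu\colon X\to Z$ on which $D=-\operatorname{div}\Omega$ is an effective exceptional divisor containing all the $C'$.

If $X$ is irrational, then the trivial group has property (F) by Lemma \ref{irr}. Assume that $X$ is rational, and apply Proposition \ref{key} to $V=\mu^*\nu^*N^1(Y)$. The group $G$ normalizes $\Gamma_V$. It acts trivially on $V$, while $\Gamma_V$ acts trivially on $V^\perp$, so the two actions on $\Pic(X)$ commute. Hence the commutators $\gamma^{-1}\sigma\gamma\sigma^{-1}$, for $\gamma\in\Gamma_V$, lie in the group of automorphisms which are trivial on both $D$ and $\Pic(X)$. This is a linear algebraic group with Lie algebra
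$$H^0(T_X(-D))\simeq H^0(\Omega^1_X)=0,$$
so it is finite. Therefore the centralizer $\Gamma'$ of $\sigma$ has finite index in $\Gamma_V$.

The $\mu$-exceptional curves are exactly the curves orthogonal to $V$. Thus $\Gamma'$ acts on $Z$, and then on $Y=Z/G$. Its image $\Gamma\subseteq\Aut(Y)$ has property (F) by Proposition \ref{key}. Moreover, $\Gamma'$ fixes each $C'$ pointwise. Hence, whenever $n_C>1$, the group $\Gamma$ fixes the valuation $\ord_C$ and acts trivially on its residue field.

It remains to lift a subgroup of finite index along the blow-ups $S=S_k\to\dots\to S_0$, where $S_0$ is the minimal resolution. Suppose that $\Gamma$ acts on $S_i$. It preserves the image $N_i$ of $N$. Let $p\in S_i$ be the next center. If $p$ is a singular point of $\Supp N_i$, its orbit is finite. Otherwise $p$ lies on a single component, whose coefficient is $\mult_pN_i>1$, and this component is fixed pointwise. In both cases a subgroup of finite index fixes $p$ and acts on $S_{i+1}$.
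\end{proof}

\begin{proof}[Proof of Theorem \ref{cy}]
By Theorem \ref{totaro}, we may assume that $Y$ is not klt. Then $\Aut(Y)$ has property (F) by Lemma \ref{irr} and Proposition \ref{rat}. Proposition \ref{red} gives a rational polyhedral fundamental domain in $\Nef^+(Y)$.

We finally check that $\Nef^+(Y)=\Nef^e(Y)$. Let $S$ be the minimal resolution. The group $H^1(\OO_Y)$ is a subspace of $H^1(\OO_S)$ which restricts to zero on every exceptional curve. If $S$ is irrational, some component of $N$ dominates the base of the ruling, and restriction to this component is injective. So $H^1(\OO_Y)=0$ in all cases. For a nef Cartier divisor $L\not\equiv0$, we have $h^2(L)=h^0(K_Y-L)=0$. Therefore $h^0(L)\geq\chi(\OO_Y)+\frac12L^2\geq1$.
\end{proof}

\section{Rational surfaces with pseudo-effective anticanonical divisor}\label{ratsec}

In this section, $S$ is a smooth projective rational surface with pseudo-effective $-K_S=P+N$ and torsion periods. We verify property (F) according to the value of $\kappa(-K_S)$, and then prove the remaining results of the introduction.

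An ample divisor $H$ satisfies $h^0(H)\leq H^2+2$, by the nonnegativity of the $\Delta$-genus (\cite{Fuj90}). Comparing with Riemann--Roch, we obtain
\begin{equation}\label{deg}
P.H+N.H=-K_S.H\leq H^2+2.
\end{equation}

\subsection{$\kappa(-K_S)=0$}

\begin{lemma}\label{k0}
If $\kappa(-K_S)=0$ and $(S,N)$ is not klt, then $\Aut(S)$ has property \textup{(F)}.
\end{lemma}

\begin{proof}
Let $g\colon S\to Y$ be the contraction of Lemma \ref{semi}. Then $Y$ is not klt. Every $g$-exceptional curve has positive coefficient in $N$, so $S$ is as in Proposition \ref{rat}. Let $\Gamma$ be the group given there. We may assume that it preserves each component of $N$.

Let $H$ be an ample divisor with $H^2=d$. As $Y$ is $\Q$-factorial, we can write $H=g^*H_0+W$, where $H_0=g_*H$ is ample and $W$ is supported on $N$. By \eqref{deg}, the degrees of $H$ on the components of $N$ are bounded. So there are finitely many possibilities for $W$, and hence for $H_0^2=d-W^2$. A multiple of $H_0$, independent of $H$, is Cartier. Thus the classes $H_0$ form finitely many $\Gamma$-orbits, and so do the classes $H$.
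\end{proof}

\subsection{$\kappa(-K_S)=1$}

We first show that translations act trivially on certain divisors over a degenerate fiber.

\begin{lemma}\label{transl}
Let $S_0\to\P^1$ be a relatively minimal genus one fibration, and let $u$ be a local coordinate on $\P^1$ vanishing at a non-multiple fiber. Let $C$ be a curve over this fiber on a smooth birational model $S'\to S_0$, and put $k=\ord_CK_{S'/S_0}$. If $\ord_Cu\geq k+2$, then a subgroup of finite index in the group of translations of $S_0$ fixes $\ord_C$ and acts trivially on $C$.
\end{lemma}

\begin{proof}
Over a small disc, $S_0$ is isomorphic to its Jacobian fibration. Its canonical bundle there has a generator $\Omega$, and the vertical vector field $\xi$ defined by $\iota_\xi\Omega=du$ generates the Lie algebra of the N\'eron model. The sections meeting the identity component form a subgroup of finite index. Near $u=0$, each of them is the exponential of $h(u)\xi$ for a holomorphic function $h$. So the corresponding translation is the time one flow of $h(u)\xi$.

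At a general point of $C$, the form $\Omega$ vanishes to order $k$, while $du$ vanishes to order at least $k+1$. Hence $\xi$ is holomorphic there and vanishes along $C$. The time one flow is thus defined near this point and fixes $C$ pointwise.
\end{proof}

\begin{lemma}\label{k1}
If $\kappa(-K_S)=1$, then $\Aut(S)$ has property \textup{(F)}.
\end{lemma}

\begin{proof}
The semiample divisor $P$ defines a genus one fibration $S\to\P^1$ with fiber $F$. We have $P\equiv\varepsilon F$ with $\varepsilon>0$, and $N$ is vertical. Let $S=S_k\to\dots\to S_0$ be a sequence of blow-downs to the relatively minimal model, and let $N_i$ be the image of $N$ on $S_i$. Then $-K_{S_i}\equiv\varepsilon F+N_i$, and every center $p\in S_i$ satisfies $\mult_pN_i\geq1$.

By the canonical bundle formula, $-K_{S_0}\equiv\frac1mF$ for an integer $m\geq1$. There is no multiple fiber if $m=1$, and there is exactly one, of type ${}_mI_n$, if $m>1$. By Zariski's lemma, $N_0=\sum t_jF_j$ is a combination of whole fibers, and $0<t_j<\frac1m$.

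Let $\Gamma$ be the group of line bundles of degree zero on the generic fiber $F_\eta$. It is finitely generated, and it acts on $S_0$ by translations. We lift a subgroup of finite index to $S$, one blow-up at a time. If the center $p\in S_i$ is a singular point of $\Supp N_i$, its orbit is finite. Otherwise $p$ lies on a component $C$ of coefficient at least one. Say that $C$ lies over $F_j$. With $k_C=\ord_CK_{S_i/S_0}$, we have
$$t_j\ord_CF_j\geq k_C+1.$$
If $F_j$ were multiple, then $(S_0,\frac1mF_j)$ would be log canonical, contradicting $t_j<\frac1m$. So $F_j$ is not multiple, and $\ord_CF_j\geq k_C+2$. By Lemma \ref{transl}, a subgroup of finite index fixes $p$. In the end we obtain a subgroup $\Gamma'\subseteq\Gamma$ of finite index which acts on $S$. We may assume that it preserves every fiber component.

Let $H$ be an ample divisor with $H^2=d$. By \eqref{deg}, the degree $n=H.F$ is bounded, and so are the degrees of $H$ on the fiber components. Translation by $a\in\Gamma'$ changes $H|_{F_\eta}$ by $\pm na$, and $n\Gamma'$ has finite index in $\Gamma$. Hence, modulo $\Gamma'$, there are finitely many possibilities for $H|_{F_\eta}$. This restriction and the degrees on fiber components determine $H$ up to a rational multiple of $F$, and the multiple is fixed by $H^2=d$.
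\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{cone}]
The two hypotheses are equivalent by Lemma \ref{semi}. If $\kappa(-K_S)=2$, then $\Nef(S)$ is rational polyhedral by \cite[Theorem 1]{TVV10}, and Theorem \ref{looijenga} applies. If $\kappa(-K_S)=0$ and $(S,N)$ is klt, then Theorem \ref{totaro} applies. The other cases follow from Lemmas \ref{k0} and \ref{k1} and Proposition \ref{red}.

Let $\Pi$ be the fundamental domain, and let $C$ be a negative curve. Projecting an ample divisor to $C^\perp$ gives a class in $\Nef^e(S)$ which has degree zero on $C$ and on no other curve. After applying an automorphism, this class lies in the relative interior of a face of $\Pi$. That face determines the image of $C$, and $\Pi$ has finitely many faces.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mds}]
By \cite{HK00}, a smooth projective rational surface is a Mori dream space if and only if its nef cone is rational polyhedral and all its nef divisors are semiample. If $S$ is a Mori dream space, then it has torsion periods by Lemma \ref{semi}. The group $\Aut^*(S)$ is finite because it permutes the primitive generators of $\Nef(S)$ faithfully.

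Conversely, suppose that $S$ has torsion periods and that $\Aut^*(S)$ is finite. By Theorem \ref{cone}, the convex cone $\Nef^e(S)$ is a finite union of rational polyhedral cones. So it is rational polyhedral, and it equals its closure $\Nef(S)$. All nef divisors are semiample by Lemma \ref{semi}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sakai}]
Let $S$ be a Mori dream rational surface with $\kappa(-K_S)=0$, and let $S\to Y$ be as in Lemma \ref{semi}. All exceptional curves have positive coefficient in $N$. Hence $Y$ has no Du Val points, and $S$ arises from the minimal resolution by blow-ups at points with $\mult_pN>1$. The cone $\Nef(Y)$ is a face of $\Nef(S)$, so it is rational polyhedral and $\Aut^*(Y)$ is finite.

Conversely, let $S$ be constructed from such a surface $Y$. Then $-K_S\equiv N$, and $\Supp N$ is the whole exceptional locus of $S\to Y$. So $\kappa(-K_S)=0$, and $S$ has torsion periods because $Y$ is $\Q$-factorial. Every automorphism of $S$ preserves $N$ and descends to $Y$. As $N^1(S)$ is spanned by $N^1(Y)$ and the components of $N$, the group $\Aut^*(S)$ is finite. Now apply Theorem \ref{mds}.
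\end{proof}

\section{Examples}\label{exsec}

In this section, we illustrate the results. The condition on periods cannot be dropped: the blow-up of $\P^2$ at nine very general points has no nontrivial automorphisms and infinitely many $(-1)$-curves (see \cite[Section 1]{Tot10}).

\begin{example}\label{dz}
Take five general lines $l_1,\dots,l_5$ in $\P^2$. Let $S$ be the blow-up at the six intersection points of $l_1,\dots,l_4$ and at $n\geq4$ general points of $l_5$. If $R_i$ is the strict transform of $l_i$, then
$$-2K_S\sim R_1+R_2+R_3+R_4+2R_5,\qquad R_1^2=\dots=R_4^2=-2,\quad R_5^2=1-n.$$
This divisor is negative definite, and it contracts to a rational log canonical singularity which is not klt. It is the type of bianticanonical divisor that occurs in \cite[Example 6.10]{DZ01} and \cite[Section 1]{Tot10}. Since $|-K_S|=\emptyset$, Theorem \ref{cone} applies.

Many automorphisms can be seen directly. Keep any three of the $n$ points, and contract the exceptional curves over the others. The result $S'$ carries an elliptic fibration given by $|-2K_{S'}|$, in which the divisor above becomes a fiber of type $I_0^*$. A translation of $S'$ permutes the four points $R_i\cap R_5$. Thus a subgroup of finite index in the translation group fixes $R_5$ pointwise. It therefore lifts to $S$, wherever the remaining points lie on $R_5$. In particular, the translates of a $(-1)$-curve of any such $S'$ give only finitely many $\Aut(S)$-orbits of curves on $S$, even when the $n$ points are very general.
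\end{example}

\begin{example}
Take a Jacobian rational elliptic surface whose only reducible fiber has type $IV^*$, so that its Mordell--Weil rank is two. By Ogg--Shafarevich theory, it is the Jacobian of a rational elliptic surface $S_0$ with one smooth double fiber. Let $F_0$ be the $IV^*$ fiber of $S_0$, so that $-K_{S_0}\equiv\frac12F_0$.

Let $S$ be the blow-up at a general point of a component of $F_0$ of multiplicity two. Then $P=0$, and $N$ is half the strict transform of $F_0$. One coefficient of $N$ is $\frac32$. Hence $|-K_S|=\emptyset$, and the contraction $Y$ of $N$ is a surface with $K_Y\equiv0$ which is not log canonical. By Lemma \ref{transl}, a group of translations of rank two acts on $S$. So $S$ is not a Mori dream space, and neither $\Nef(S)$ nor $\Nef(Y)$ is rational polyhedral. Both surfaces satisfy the cone conjecture by Theorems \ref{cone} and \ref{cy}.
\end{example}

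\begin{thebibliography}{AMRT}

\bibitem[AHL10]{AHL10} M. Artebani, J. Hausen, and A. Laface, \emph{On Cox rings of K3 surfaces}, Compos. Math. \textbf{146} (2010).

\bibitem[AL11]{AL11} M. Artebani and A. Laface, \emph{Cox rings of surfaces and the anticanonical Iitaka dimension}, Adv. Math. \textbf{226} (2011).

\bibitem[Art62]{Art62} M. Artin, \emph{Some numerical criteria for contractability of curves on algebraic surfaces}, Amer. J. Math. \textbf{84} (1962).

\bibitem[AMRT]{AMRT} A. Ash, D. Mumford, M. Rapoport, and Y.-S. Tai, \emph{Smooth compactifications of locally symmetric varieties}, 2nd ed., Cambridge Univ. Press, 2010.

\bibitem[CS08]{CS08} D. Chen and C. Schnell, \emph{Surfaces with big anticanonical class}, preprint, 2008.

\bibitem[DZ01]{DZ01} I. Dolgachev and D.-Q. Zhang, \emph{Coble rational surfaces}, Amer. J. Math. \textbf{123} (2001), 79--114.

\bibitem[Fuj90]{Fuj90} T. Fujita, \emph{Classification theories of polarized varieties}, Cambridge Univ. Press, 1990.

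\bibitem[GHK15]{GHK15} M. Gross, P. Hacking, and S. Keel, \emph{Moduli of surfaces with an anti-canonical cycle}, Compos. Math. \textbf{151} (2015).

\bibitem[HK00]{HK00} Y. Hu and S. Keel, \emph{Mori dream spaces and GIT}, Michigan Math. J. \textbf{48} (2000).

\bibitem[HP1]{HP1} D. Hwang and J. Park, \emph{Redundant blow-ups of rational surfaces with big anticanonical divisor}, arXiv preprint, 2014.

\bibitem[HP2]{HP2} D. Hwang and J. Park, \emph{Cox rings of rational surfaces and redundant blow-ups}, arXiv:1303.2274.

\bibitem[KM98]{KM98} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem[LT11]{LT11} A. Laface and D. Testa, \emph{Nef and semiample divisors on rational surfaces}, arXiv:1104.4270.

\bibitem[LSX26]{LSX26} V. Lazi\'c, I. Stenger, and Z. Xie, \emph{Generalised Cone Conjecture, I: Beyond Calabi--Yau}, arXiv:2608.26079.

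\bibitem[Li25]{Li25} J. Li, \emph{A cone conjecture for log Calabi--Yau surfaces}, Forum Math. Sigma \textbf{13} (2025), e15.

\bibitem[Loo81]{Loo81} E. Looijenga, \emph{Rational surfaces with an anticanonical cycle}, Ann. of Math. \textbf{114} (1981).

\bibitem[Loo14]{Loo14} E. Looijenga, \emph{Discrete automorphism groups of convex cones of finite type}, Compos. Math. \textbf{150} (2014).

\bibitem[MY15]{MY15} E. Markman and K. Yoshioka, \emph{A proof of the Kawamata--Morrison cone conjecture for holomorphic symplectic varieties of $K3^{[n]}$ or generalized Kummer deformation type}, Int. Math. Res. Not. (2015).

\bibitem[Rei88]{Rei88} I. Reider, \emph{Vector bundles of rank 2 and linear systems on algebraic surfaces}, Ann. of Math. \textbf{127} (1988).

\bibitem[Sak84]{Sak84} F. Sakai, \emph{Anticanonical models of rational surfaces}, Math. Ann. \textbf{269} (1984).

\bibitem[Ser26]{Ser26} D. Serebrennikov, \emph{Constructibility aspects of the cone conjecture}, arXiv:2604.27303.

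\bibitem[Ste85]{Ste85} H. Sterk, \emph{Finiteness results for algebraic K3 surfaces}, Math. Z. \textbf{189} (1985).

\bibitem[TVV]{TVV10} D. Testa, A. V\'arilly-Alvarado, and M. Velasco, \emph{Big rational surfaces}, Math. Ann. \textbf{351} (2011).

\bibitem[Tot10]{Tot10} B. Totaro, \emph{The cone conjecture for Calabi--Yau pairs in dimension two}, Duke Math. J. \textbf{154} (2010); arXiv:0901.3361.

\end{thebibliography}

\end{document}
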